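\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\kj}{\mathcal{J}}
\newcommand{\ks}{\mathcal{S}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\tr}{\mathfrak{t}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\End}{{\rm End}_{\rm Hdg}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\id}{{\rm id}}
\renewcommand{\cong}{\simeq}

\begin{document}

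\title[K3 surfaces with cyclotomic symmetry]{K3 surfaces with cyclotomic symmetry: Isogenies, Inose pencils, and Chow motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We prove the finite-dimensionality conjecture of Kimura and O'Sullivan for all complex projective K3 surfaces with an automorphism of finite order that multiplies the two-form by a root of unity other than $\pm1$. We also prove it for all K3 surfaces whose transcendental Hodge structure has multiplication by $\QQ(\sqrt{-1})$ or $\QQ(\sqrt{-3})$, and deduce the Hodge conjecture for the product of such a surface with any other projective K3 surface. The surfaces are moved by isogenies into eight explicit families. The family of order four is then treated by passing to a Jacobian fibration which covers a uniruled threefold.
\end{abstract}

\maketitle

According to a conjecture of Kimura \cite{Kimura} and O'Sullivan, every Chow motive is finite-dimensional. For a complex projective K3 surface $S$ this is a question about the transcendental summand $\tr(S)$ of the rational Chow motive $\hh(S)$, whose cohomology is the rational transcendental lattice $T(S)$, see \cite{KMP}. We say that $S$ is \emph{of product type} if there are smooth projective curves $C$ and $C'$, not necessarily connected, such that
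$$\tr(S)\ \text{ is a direct summand of }\ \hh^1(C)\otimes\hh^1(C').$$
In this case $\hh(S)$ is of abelian type and, therefore, finite-dimensional.

We establish this property for K3 surfaces with a symmetry that acts on the two-form $\sigma$ with order at least three. After recalling what is known, we state the results first for automorphisms and then for Hodge endomorphisms.

\subsection{} The known K3 surfaces with finite-dimensional motive include the following.
\smallskip

\noindent
(i) \emph{Large Picard number.} These are the Kummer surfaces, the surfaces with $\rho\geq19$ \cite{Pedrini}, and the families of generic Picard number $16$ studied by Floccari and Fu \cite{FF} and by Gu \cite{Gu}.
\smallskip

\noindent
(ii) \emph{Surfaces dominated by a product of curves.} Many K3 surfaces with a non-symplectic automorphism are of this kind, see \cite{GP,vG,LSY}.
\smallskip

\noindent
(iii) \emph{Automorphisms of order three.} Bolognesi and Laterveer \cite{BL} use cyclic cubic fourfolds to treat the two nine-dimensional families of K3 surfaces with a non-symplectic automorphism of order three.
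\smallskip

Our first result covers all non-symplectic automorphisms of finite order except the anti-symplectic ones.

\begin{thm}\label{thm:aut}
Let $S$ be a complex projective K3 surface with an automorphism $g$ of finite order such that $g^\ast\sigma\ne\pm\sigma$. Then $S$ is of product type. In particular, its Chow motive is of abelian type and finite-dimensional.
\end{thm}

\subsection{} In most cases the symmetry need not come from an automorphism. Recall that $\End(T(S))$ is a number field, which we view as a subfield of $\CC$ through its action on $\sigma$, see \cite[Ch.\ 3]{HuyK3}.

\begin{thm}\label{thm:end}
Let $S$ be a complex projective K3 surface such that $\End(T(S))$ contains a primitive $m$-th root of unity. Assume that $m=3$, or $m=4$, or $m$ is an odd prime with $\rho(S)\geq m$. Then $S$ is of product type.

For $m=3$ or $4$ one can take for $C'$ the elliptic curve with complex multiplication by $\ZZ[\zeta_m]$.
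\end{thm}

There is no condition on the Picard number for $m=3$ and $4$. The following consequence concerns Hodge morphisms that need not be multiples of isometries.

\begin{cor}\label{cor:HC}
Assume that $\End(T(S))$ contains $\sqrt{-1}$ or $\sqrt{-3}$, and let $S'$ be any complex projective K3 surface. Then the Hodge conjecture holds for $S\times S'$, and every isomorphism of Hodge structures $T(S)\cong T(S')$ lifts to an isomorphism of Chow motives $\tr(S)\cong\tr(S')$.
\end{cor}

For Hodge isometries this is known for all projective K3 surfaces, by work of Buskin \cite{Buskin} and Huybrechts \cite{HuyIso}. Varesco \cite{Varesco} proved the algebraicity of certain Hodge similarities, using symplectic automorphisms or assuming that the Kuga--Satake correspondence is algebraic. The corollary applies to non-isogenous surfaces of Picard number two, see Example \ref{ex:sim}.

\subsection{} By \cite{HuyIso}, isogenous K3 surfaces are linked by a chain of derived equivalences twisted by Brauer classes, and so have the same motive. We show that every surface in Theorems \ref{thm:aut} and \ref{thm:end} is isogenous to a member of one of eight explicit families. Reductions of this kind, through rational embeddings of quadratic spaces, also appear in \cite{Floccari,Gu}. Here we use Hermitian spaces, whose role for K3 surfaces is studied in \cite{BGS}.

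The members of seven of the families are dominated by products of curves, as is well known. The new geometry concerns the remaining one, the nine-dimensional family of elliptic K3 surfaces
\begin{equation}\label{eqn:S4}
S\colon\ y^2=x^3+a(t^2)\,x+t\,b(t^2),\qquad \deg a\leq4,\ \deg b\leq5,
\end{equation}
with the automorphism $g(x,y,t)=(-x,iy,-t)$, cf.\ \cite{AS}. Let $E$ be the elliptic curve $\eta^2=\xi^3+\xi$ with the automorphism $\gamma(\xi,\eta)=(-\xi,i\eta)$.

\begin{thm}\label{thm:four}
Assume that the discriminant of (\ref{eqn:S4}) has $24$ distinct zeros on $\PP^1$. Then any smooth projective model $Z$ of $(S\times E)/\langle g\times\gamma^{-1}\rangle$ satisfies $\CH_0(Z)\otimes\QQ\cong\QQ$.
\end{thm}

This makes van Geemen's half twist \cite{vG} of $T(S)$ algebraic. For the proof we replace a genus one fibration on $(S\times E)/\langle g^2\times\gamma^2\rangle$ by its Jacobian, in the manner of Bloch, Kas, and Lieberman \cite{BKL}. The Jacobian has additional involutions. One of its quotients is a pencil of Inose surfaces \cite{Inose}, and this threefold turns out to be uniruled.

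\smallskip
\noindent{\bf Conventions:} We work over $\CC$. Chow groups and motives have rational coefficients and $\hh$ is contravariant. Two K3 surfaces are \emph{isogenous} if their rational second cohomologies are Hodge isometric.

\section{Symmetric families}\label{sec:Fam}
In this section we write down the eight families and show that their general members are of product type.

\subsection{} We begin with two lemmas on motives. Both are standard in nature; for the second compare \cite{GG}. By a Tate motive we mean a sum of motives $\QQ(n)$.

\begin{lem}\label{lem:prune}
Let $S$ be a projective K3 surface. Assume that $\tr(S)$ is a direct summand of a finite sum of Tate motives and of motives $\hh(C_j\times C_j')(n_j)$, where $C_j$ and $C'_j$ are smooth projective curves. Then $S$ is of product type. If all $C_j'$ are equal to one curve $C'$, then this curve can be used in the definition.
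\end{lem}

\begin{proof}
Write the sum as $P\oplus P'$, where $P$ collects the summands $\hh^1(C_j)\otimes\hh^1(C'_j)$ with $n_j=0$. Only Tate motives contribute to $H^2(P')$, so every morphism of Hodge structures $T(S)\to H^2(P')$ is zero. Hence the composition $\tr(S)\to P\to\tr(S)$ is the identity on cohomology. As $\tr(S)$ is a summand of a finite-dimensional motive, Kimura's nilpotence theorem \cite[Prop.\ 7.5]{Kimura} shows that the composition is invertible. It remains to take disjoint unions of the curves.
\end{proof}

By the blow-up formula, the lemma applies whenever there is a dominant rational map $C\times C'\dashrightarrow S$.

\begin{lem}\label{lem:three}
Let $Z$ be a smooth projective threefold and let $p\in\CH^3(Z\times Z)$ be an idempotent with $p={}^tp$ and $p_\ast\CH_0(Z)=0$. Then $(Z,p)$ is a direct summand of a finite sum of Tate motives and Tate twists of motives of curves.
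\end{lem}

\begin{proof}
By Bloch--Srinivas \cite{BS}, the class $p$ is supported on the product of a divisor with $Z$. So $p=\alpha\circ j^\ast$, where $j\colon D\to Z$ is a desingularization of the divisor and $\alpha\in\CH^2(D\times Z)$. Then
$$p={}^tp\circ p=j_\ast\circ c\circ j^\ast\quad\text{with}\quad c={}^t\alpha\circ\alpha\in\CH^1(D\times D).$$
It suffices to factor $c$ through a sum of the stated form. We can do this on each component $D_1\times D_2$ separately.

Let $C\subset D_2$ be a smooth ample curve. The restriction $\Pic^0(D_2)\to\Pic^0(C)$ has finite kernel, so it has a retraction up to isogeny, induced by some $\beta\in\CH^1(C\times D_2)$. The difference $c-\beta\circ c|_{D_1\times C}$ induces the zero map from the Albanese variety of $D_1$ to $\Pic^0(D_2)$. It is therefore a sum of pull-backs from the two factors, and these factor through Tate motives. The term $\beta\circ c|_{D_1\times C}$ factors through $\hh(C)(-1)$.
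\end{proof}

\subsection{}\label{sec:table} For $m\in\{3,4,5,7,11,13,17,19\}$ we put $\zeta=\zeta_m=e^{2\pi i/m}$ and
$$r_m=\lfloor21/\varphi(m)\rfloor.$$
Consider the following families, cf.\ \cite{AST} for prime $m$.
$$\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l|l|c|c|c}
m&\text{equation}&g(x,y,t)&n_m&c_m&r_m\\\hline
3&y^2=x^3+f(t),\ \deg f=12&(\zeta x,y,t)&13&4&10\\
4&y^2=x^3+a(t^2)x+t\,b(t^2)&(-x,iy,-t)&11&2&10\\
5&y^2=t^5+f(x),\ \deg f=6&(x,y,\zeta t)&7&3&5\\
7&y^2=x^3+ax^2+(t^7+b)x+c&(x,y,\zeta t)&3&1&3\\
11&y^2=x^3+ax+b+t^{11}&(x,y,\zeta t)&2&1&2\\
13&y^2=x^3+t^5x+t&(\zeta^5x,\zeta y,\zeta^2t)&0&0&1\\
17&y^2=x^3+t^7x+t^2&(\zeta^7x,\zeta^2y,\zeta^2t)&0&0&1\\
19&y^2=x^3+t^7x+t&(\zeta^7x,\zeta y,\zeta^2t)&0&0&1
\end{array}$$
For $m=5$ the general member is a double plane branched along a smooth sextic. In the other cases it is the Weierstrass model of an elliptic K3 surface. The automorphism $g$ has order $m$ and multiplies $\sigma=dx\wedge dt/y$ by a primitive $m$-th root of unity.

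The number of parameters is $n_m$. We fix a dense Zariski open subset $U_m$ of the parameter space over which the minimal resolutions form a smooth projective family $\ks\to U_m$. For $m=4$ we also require the hypothesis of Theorem \ref{thm:four}. It holds for general $a$ and $b$, because the pencil spanned by the binary forms $a(s)^3$ and $s\,b(s)^2$ of degree $12$ is then base point free. The column $c_m$ is explained in the next proof.

\begin{lem}\label{lem:moduli}
The points $u\in U_m$ for which $\ks_u$ is isomorphic to a given K3 surface lie in a countable union of subvarieties of codimension at least $r_m-1$.
\end{lem}

\begin{proof}
For $m\geq13$ there is nothing to prove. A K3 surface has only countably many automorphisms, elliptic fibrations with a section, and polarizations of degree two. Two members which are isomorphic together with $g$ and the fibration and section, resp.\ the polarization, differ by a change of coordinates that commutes with $g$ and preserves the form of the equation.

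For $m=3$ these changes are the automorphisms of the $t$-line and the rescalings $(x,y)\mapsto(\mu^2x,\mu^3y)$. For $m=4$ they are the maps $t\mapsto\lambda t^{\pm1}$ and the same rescalings. For $m=5$ they are the affine substitutions in $x$ and the maps $(y,t)\mapsto(\mu y,\lambda t)$ with $\mu^2=\lambda^5$. For $m=7$ and $11$ they are the maps $(x,y,t)\mapsto(\mu^2x,\mu^3y,\lambda t)$ with $\lambda^7=\mu^4$, resp.\ $\lambda^{11}=\mu^6$. In each case they form a group of dimension $c_m$, and $n_m-c_m=r_m-1$.
\end{proof}

\begin{prop}\label{prop:odd}
For $m\ne4$ all fibres of $\ks\to U_m$ are of product type. For $m=3$ one can take for $C'$ the curve $\eta^2=\xi^3+1$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:prune} it is enough to dominate the fibres by products of curves. For $m=3$ take the curve $w^6=f(t)$ and put $(x,y)=(w^2\xi,w^3\eta)$.

A surface $y^2=f_1(x)+f_2(x)t^n$ with $f_1f_2\ne0$ and $n\ne0$ is dominated by the product of the curve with function field $\CC(x,f_1^{1/2},(f_1/f_2)^{1/n})$ and the curve $\eta^2=1+\tau^n$. The map is given by $y=f_1^{1/2}\eta$ and $t=(f_1/f_2)^{1/n}\tau$. This covers $m=5,7,11$.

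The last three equations are of the form $y^2=x^3+t^kx+t^l$. The substitution $(x,y,t)=(\tau^{2k}X,\tau^{3k}Y,\tau^4)$ turns them into $Y^2=X^3+X+\tau^{4l-6k}$, which is of the type just treated.
\end{proof}

\subsection{}\label{sec:four} Let now $S$ be as in Theorem \ref{thm:four}. We write
$$A=a(t^2),\qquad B=t\,b(t^2),\qquad \delta=A^3+\tfrac{27}{4}B^2.$$
The hypothesis implies $A\ne0$ and $\delta\ne0$. Both are even polynomials in $t$.

For an irreducible variety $Z$ let $A_0(Z)$ be the group of zero-cycles of degree zero, with rational coefficients and modulo rational equivalence, on a smooth projective model of $Z$. It is a birational invariant and is spanned by differences of points in any dense open subset. For a finite group $G$ of birational automorphisms one has $A_0(Z/G)=A_0(Z)^G$.

The automorphisms $g^2$ and $\gamma^2$ are the elliptic involutions $y\mapsto-y$ and $\eta\mapsto-\eta$. With $v=y/\eta$, the quotient $V=(S\times E)/\langle g^2\times\gamma^2\rangle$ is thus birational to the threefold
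\begin{equation}\label{eqn:V}
x^3+Ax+B=v^2(\xi^3+\xi).
\end{equation}
The automorphism $g\times\gamma$ induces on $V$ the involution
$$\tau(t,v,x,\xi)=(-t,v,-x,-\xi).$$
We regard (\ref{eqn:V}) as a plane cubic $\Gamma$ over the field $k=\CC(t,v)$. The next formula goes back to Inose \cite{Inose}, see also \cite{KK}. We include the computation, since the precise quadratic twist matters.

\begin{lem}\label{lem:Jac}
The cubic $\Gamma$ is smooth and its Jacobian is the elliptic curve
\begin{equation}\label{eqn:J}
Y^2=X^3-3AX-v^2-\delta/v^2
\end{equation}
over $k$.
\end{lem}

\begin{proof}
We first pass to $k'=k(w)$ with $w^3=v$. Put $z=-w^2\xi$ and $q=w^4$, so that (\ref{eqn:V}) becomes $x^3+z^3+Ax+qz+B=0$. Substituting $x=\mu+\nu$ and $z=\mu-\nu$ gives
$$6\mu\nu^2+(A-q)\nu+2\mu^3+(A+q)\mu+B=0.$$
The discriminant of this quadratic equation in $\nu$ is the quartic
$$Q(\mu)=-48\mu^4-24(A+q)\mu^2-24B\mu+(A-q)^2.$$
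The invariants of a quartic $e_4\mu^4+e_2\mu^2+e_1\mu+e_0$ are $I=12e_4e_0+e_2^2$ and $J=72e_4e_2e_0-27e_4e_1^2-2e_2^3$. For $Q$ one finds
$$27I=12^4\cdot3Aq\quad\text{and}\quad27J=12^6(\delta+q^3).$$
In particular $4I^3\ne J^2$. So $\Gamma_{k'}$ is birational to the genus one curve $N^2=Q(\mu)$, and hence is smooth. The Jacobian of this curve is $Y^2=X^3-27IX-27J$, see \cite{An}. Rescaling $X$ by $12^2w^2$ and $Y$ by $12^3w^3$ yields (\ref{eqn:J}).

Both coefficients in (\ref{eqn:J}) are non-zero, so the automorphism group of this elliptic curve over $\bar k$ is $\{\pm1\}$. The Jacobian of $\Gamma$ is therefore a quadratic twist of (\ref{eqn:J}). The twist becomes trivial over the cubic extension $k'$ and so is trivial.
\end{proof}

Let $\kj$ be the threefold defined by (\ref{eqn:J}). The sign changes $\varepsilon_t,\varepsilon_v,\varepsilon_Y$ of the coordinates $t,v,Y$ generate a group $G\cong(\ZZ/2\ZZ)^3$ acting on $\kj$.

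\begin{lem}\label{lem:inj}
There is a dominant rational map $\phi\colon V\dashrightarrow\kj$ such that $\phi_\ast\colon A_0(V)\to A_0(\kj)$ is injective and $\phi\circ\tau=\tau'\circ\phi$ for some $\tau'\in G$.
\end{lem}

\begin{proof}
On $\Gamma$ define $\phi(P)=\ko(3P)\otimes\ko(-1)$. For a general point $P\in V$, the cycle $\phi^\ast\phi_\ast[P]$ is the sum of the nine translates of $P$ by $3$-torsion points, taken inside the genus one curve through $P$. This sum equals $9[P]$ in the rational Chow group of the curve. Hence $\phi^\ast\phi_\ast=9$, which proves injectivity.

Since $\tau$ is linear in $x$ and $\xi$, it preserves $\ko(1)$. It thus induces a birational automorphism $\tau'$ of $\kj$ with $\phi\circ\tau=\tau'\circ\phi$, which lies over $(t,v)\mapsto(-t,v)$ and respects the group law. Then $\varepsilon_t\circ\tau'$ is an automorphism of the elliptic curve (\ref{eqn:J}) over $k$, so it is $\id$ or $\varepsilon_Y$.
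\end{proof}

The main point is the following property of the quotient $\kj/\langle\varepsilon_t,\varepsilon_v\rangle$. With $s=t^2$, $u=v^2$, and $d(s)=a(s)^3+\tfrac{27}{4}s\,b(s)^2$, it is the threefold
\begin{equation}\label{eqn:F}
Y^2=X^3-3a(s)X-u-d(s)/u.
\end{equation}
Its fibres over the $s$-line are the Inose surfaces associated with $E$ and the fibres of $S\to\PP^1$.

\begin{prop}\label{prop:Inose}
The threefold (\ref{eqn:F}) is uniruled and its group $A_0$ is zero.
\end{prop}

\begin{proof}
Put $h=Y^2-X^3+3a(s)X$. Then (\ref{eqn:F}) reads $(2u+h)^2=h^2-4d$. Let $\pi\colon\mathbb V\to\PP^1$ be the total space of $\ko(2)\oplus\ko(3)$ over the $s$-line, with fibre coordinates $X$ and $Y$. Then $h$ is a section of $\pi^\ast\ko(6)$ and $d$ is a section of $\ko(12)$. So (\ref{eqn:F}) is birational to the double cover $F^\circ\to\mathbb V$ branched along the divisor $\Delta$ of $h^2-4d$.

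The equation of $\Delta$ is monic in $Y$, so $\Delta$ contains no fibre of $\pi$. On the geometric generic fibre it is the product of the two distinct irreducible polynomials $h\pm2\sqrt d$. Hence $\Delta$ is reduced. The singular locus of $F^\circ$ lies over that of $\Delta$, which has dimension at most one. As $\omega_{\mathbb V}\cong\pi^\ast\ko(-7)$, the canonical bundle of $F^\circ$ is the pull-back of $\ko(-1)$.

The bundle $\ko(2)\oplus\ko(3)$ is globally generated of rank two. So its general section avoids the singular locus of $\Delta$, and these sections sweep out a dense open subset of $\mathbb V$. The irreducible components of their preimages are complete curves in the smooth locus of $F^\circ$ on which the canonical bundle has negative degree. Choose a smooth projective model $F$ that contains the smooth locus of $F^\circ$ as an open subset. Then a general point of $F$ lies on an irreducible curve of negative canonical degree, and $F$ is uniruled by the criterion of Miyaoka and Mori \cite{MM}.

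Let $F\dashrightarrow R$ be the maximal rationally connected fibration, with $R$ smooth and projective. Then $\dim R\leq2$ and $A_0(F)\cong A_0(R)$. The spaces of holomorphic one-forms and two-forms on $S\times E$ are spanned by $d\xi/\eta$ and $\sigma$, and $g^2\times\gamma^2$ acts on both by $-1$. Since $R$ is dominated by $V$, it has no non-zero holomorphic one-forms or two-forms. This settles the case $\dim R\leq1$.

If $R$ is a surface, the general fibre of $F\dashrightarrow R$ is a rational curve. The elliptic curves obtained by fixing general $s$ and $u$ in (\ref{eqn:F}) are therefore not contracted. So $R$ is covered by curves of geometric genus at most one and is not of general type. As $p_g(R)=q(R)=0$, the theorem of Bloch, Kas, and Lieberman \cite{BKL} gives $A_0(R)=0$.
\end{proof}

\noindent
{\it Proof of Theorem \ref{thm:four}.}
We determine the action of $G$ on $A_0(\kj)$. The quotient $\kj/\langle\varepsilon_Y\rangle$ is rational, so $\varepsilon_Y$ acts by $-1$. With $N=vY$, the quotient $\kj/\langle\varepsilon_v\varepsilon_Y\rangle$ is given by
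$$N^2+u^2-(X^3-3AX)\,u+\delta=0.$$
This is a conic bundle over the $(t,X)$-plane, and so its group $A_0$ is zero. Hence $\varepsilon_v\varepsilon_Y$ acts by $-1$ and $\varepsilon_v$ acts trivially. Proposition \ref{prop:Inose} now shows that $\varepsilon_t$ acts by $-1$. Thus every element of $G$ acts by a scalar. By Lemma \ref{lem:inj}, the involution $\tau$ acts on $A_0(V)$ by $1$ or by $-1$.

We have $g^\ast\sigma=-i\sigma$ and $\gamma^\ast(d\xi/\eta)=i\,d\xi/\eta$. So the three-form $\sigma\wedge d\xi/\eta$ descends to a holomorphic form on a smooth projective model of $V/\langle\tau\rangle$. By the theorem of Mumford and Roitman \cite[Thm.\ 10.17]{Voisin}, $A_0(V)^\tau\ne0$. Hence $\tau$ acts by $1$.

Finally, $\id\times\gamma^2$ acts on $A_0(V)$ by $-1$, because the quotient $(S/\langle g^2\rangle)\times(E/\langle\gamma^2\rangle)$ is rational. Therefore $g\times\gamma^{-1}=(g\times\gamma)\circ(\id\times\gamma^2)$ acts on $A_0(V)$ by $-1$ and has no non-zero invariants.\qed

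\begin{cor}\label{cor:four}
All fibres of $\ks\to U_4$ are of product type, with $C'=E$.
\end{cor}

\begin{proof}
Let $S$ be a fibre and put $N=(S,\tfrac12(1-g^2))$. As $S/\langle g^2\rangle$ is a smooth rational surface, $\hh(S)$ is the sum of $N$ and a Tate motive. Also $\hh^1(E)=(E,\tfrac12(1-\gamma^2))$. Let
$$M\subset N\otimes\hh^1(E)$$
be the summand of invariants of $g\times\gamma^{-1}$. Its projector is symmetric, and it maps $\CH_0(S\times E)$ into the invariant cycles of degree zero. These vanish by Theorem \ref{thm:four}. So, by Lemma \ref{lem:three}, $M$ is a summand of a sum of Tate motives and Tate twists of motives of curves.

Extend coefficients to $K=\QQ(i)$ and decompose $N_K=N_i\oplus N_{-i}$ and $\hh^1(E)_K=L_i\oplus L_{-i}$ into eigenspaces for $g$ and $\gamma$. Then
$$M_K=(N_i\otimes L_i)\oplus(N_{-i}\otimes L_{-i}).$$
Poincar\'e duality gives $L_{-i}\cong L_i^\vee(-1)$. The categorical dimension of $L_i$ is $-1\ne0$, so $K(-1)$ is a summand of $L_i\otimes L_{-i}$. Hence $N_K(-1)$ is a summand of $(M\otimes\hh^1(E))_K$. Restricting coefficients shows that $N(-1)$ is a summand of $(M\otimes\hh^1(E))^{\oplus2}$, and Lemma \ref{lem:prune} applies.
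\end{proof}

\section{Hermitian Hodge structures}\label{sec:Herm}
We next show that the eight families exhaust the relevant isogeny classes. Throughout, $m$ is one of the numbers in \S\ref{sec:table}, $K=\QQ(\zeta_m)\subset\CC$, and $K^0=K\cap\RR$.

\subsection{} Let $W$ be a finite-dimensional $K$-vector space with a non-degenerate symmetric $\QQ$-bilinear form $(~.~)$ such that $(\lambda x.y)=(x.\bar\lambda y)$ for all $\lambda\in K$. Then $(x.y)={\rm Tr}_{K/\QQ}\,h(x,y)$ for a unique Hermitian form $h$.

\begin{definition}
We call $W$ \emph{admissible} if $h$ has signature $(1,\dim_KW-1)$ at the real place of $K^0$ given by $K^0\subset\RR$ and is negative definite at all other real places.
\end{definition}

\begin{ex}\label{ex:adm}
(i) Let $S$ be a projective K3 surface with $K\subset\End(T(S))$. The adjoint of a Hodge endomorphism acts on $\sigma$ by the complex conjugate scalar. The space $T(S)\otimes\RR$ has exactly two positive directions, spanned by the real and imaginary parts of $\sigma$. Hence $T(S)$ is admissible.

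(ii) Let $g$ be an automorphism of finite order of $S$ that multiplies $\sigma$ by a primitive $m$-th root of unity. Put
$$W(g)=\ker\big(\Phi_m(g^\ast)\big)\subset H^2(S,\QQ),$$
where $\Phi_m$ is the cyclotomic polynomial. We let $\zeta_m$ act by the power of $g^\ast$ that has eigenvalue $\zeta_m$ on $\sigma$. Then $W(g)$ contains $T(S)$ and is orthogonal to a $g$-invariant ample class. So $W(g)$ is admissible and $\dim_KW(g)\leq r_m$.

Assume in addition that $m$ is prime and that the order of $g$ is a power of $m$. Then the orthogonal projector onto $W(g)$ lies in $\ZZ[1/m][g^\ast]$, so $W(g)\cap H^2(S,\ZZ[1/m])$ is unimodular over $\ZZ[1/m]$. As $K$ is unramified outside $m$, this is an $\ko_K[1/m]$-lattice which is self-dual for $h$.
\end{ex}

We use two classical facts, see \cite[Ch.\ 10, \S1]{Scharlau}. By a theorem of Landherr, Hermitian spaces over $K$ are classified by their dimension, their signatures, and their determinant in $(K^0)^\ast/N(K^\ast)$, where $N$ is the norm of $K/K^0$. By a theorem of Jacobson, for $K^0=\QQ$ they are determined by the underlying quadratic space.

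\begin{lem}\label{lem:embed}
Let $T$ and $W$ be admissible. There is a $K$-linear isometric embedding $T\hookrightarrow W$ in each of the following cases.

{\rm (i)} $\dim_KT<\dim_KW$.

{\rm (ii)} $m=3$ or $4$, both spaces have dimension $10$ over $K$, and both embed as quadratic spaces into the rational K3 lattice $\Lambda_\QQ$.

{\rm (iii)} $m$ is prime, the two spaces have the same dimension, and both contain a self-dual $\ko_K[1/m]$-lattice.
\end{lem}

\begin{proof}
Put $e=\dim_KW-\dim_KT$ and $c=(-1)^e\det W/\det T$. By admissibility, $c\in K^0$ is totally positive.

(i) The Hermitian spaces $T\oplus\langle-1,\ldots,-1,-c\rangle$, with $e$ added diagonal entries, and $W$ have the same invariants.

(ii) The quadratic form underlying a Hermitian line over $K$ has determinant $3$, resp.\ $1$, modulo squares. So the quadratic spaces $T$ and $W$ have square determinant. Since $\det\Lambda_\QQ=-1$, their orthogonal complements are binary forms of determinant $-1$, i.e.\ hyperbolic planes. By Witt cancellation, $T$ and $W$ are isometric quadratic spaces. Now apply Jacobson's theorem.

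(iii) At a finite place of $K^0$ not dividing $m$, the class of $c$ is represented by a unit and $K/K^0$ is unramified. So $c$ is a local norm there, as it is at all real places. Only one place of $K^0$ divides $m$, and by Hilbert reciprocity $c$ is a local norm at this place too. By the Hasse norm theorem $c\in N(K^\ast)$, and hence $T\cong W$.
\end{proof}

\subsection{} For admissible $W$ let $W^+\subset W\otimes_\QQ\CC$ be the subspace on which $K$ acts through the inclusion $K\subset\CC$. The associated period domain is the ball
$$\BB(W)=\{\,[\sigma]\in\PP(W^+)\mid(\sigma.\bar\sigma)>0\,\}$$
of dimension $\dim_KW-1$. Let ${\rm U}(W)$ be the group of $K$-linear isometries of $W$.

\begin{lem}\label{lem:dense}
Every orbit of ${\rm U}(W)$ in $\BB(W)$ is dense.
\end{lem}

\begin{proof}
The real unitary group ${\rm U}(W^+)$ acts transitively on the ball, so it suffices to show that ${\rm U}(W)$ is dense in it. The skew-Hermitian endomorphisms of $W$ are dense in those of $W^+$, since $K^0$ is dense in $\RR$. The Cayley transform $\theta\mapsto(1+\theta)(1-\theta)^{-1}$ then shows that the closure of ${\rm U}(W)$ contains all elements of ${\rm U}(W^+)$ without eigenvalue $-1$. These form a dense subset.
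\end{proof}

Fix a contractible open subset $U\subset U_m$ and identify the cohomology groups of the fibres $\ks_u$, $u\in U$, by parallel transport. The spaces $W(g)$ are then all identified with one admissible space $W_m$, and we obtain a holomorphic period map $U\to\BB(W_m)$.

\begin{prop}\label{prop:move}
{\rm (i)} One has $\dim_KW_m=r_m$, and the image of the period map contains a non-empty open subset of $\BB(W_m)$.

{\rm (ii)} Let $S$ be a projective K3 surface with $K\subset\End(T(S))$. If there is a $K$-linear isometric embedding $T(S)\hookrightarrow W_m$, then $S$ is isogenous to a fibre of $\ks\to U_m$.
\end{prop}

\begin{proof}
(i) By the Global Torelli theorem and Lemma \ref{lem:moduli}, the fibres of the period map have codimension at least $r_m-1$. So the map has rank at least $r_m-1$ at some point. On the other hand, $\dim\BB(W_m)\leq r_m-1$ by Example \ref{ex:adm}. Thus equality holds and the map is a submersion at that point.

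(ii) Let $j$ be the embedding. Then $[j(\sigma)]\in\BB(W_m)$. By (i) and Lemma \ref{lem:dense}, we can compose $j$ with an element of ${\rm U}(W_m)$ such that $[j(\sigma)]$ becomes the period of a fibre $\ks_u$. The transcendental lattice is the smallest rational subspace whose complexification contains the two-form. Hence $j$ is a Hodge isometry $T(S)\cong T(\ks_u)$. By Witt's theorem it extends to an isometry $H^2(S,\QQ)\cong H^2(\ks_u,\QQ)$, which respects the Hodge structures because the orthogonal complements are of type $(1,1)$.
\end{proof}

\section{From Hodge structures to motives}
We now combine the two previous sections and derive some consequences for algebraic cycles.

\subsection{} The link is provided by \cite[Thm.\ 0.2]{HuyIso}: isogenous complex projective K3 surfaces have isomorphic rational Chow motives. Together with Lemma \ref{lem:prune}, it shows that being of product type, with a given curve $C'$, depends only on the isogeny class. So Propositions \ref{prop:odd} and \ref{prop:move} and Corollary \ref{cor:four} give the following.

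\begin{cor}\label{cor:crit}
Let $S$ be a projective K3 surface with $\QQ(\zeta_m)\subset\End(T(S))$ such that $T(S)$ embeds into $W_m$ as a Hermitian space. Then $S$ is of product type. For $m=3$ or $4$ one can take for $C'$ the elliptic curve with complex multiplication by $\ZZ[\zeta_m]$.\qed
\end{cor}

\noindent
{\it Proof of Theorem \ref{thm:end}.}
Since $\varphi(m)\leq\dim_\QQ T(S)\leq21$, the number $m$ occurs in \S\ref{sec:table} and $\dim_KT(S)\leq r_m$. For $m=3$ or $4$ the required embedding exists by Lemma \ref{lem:embed}, (i) or (ii). If $m$ is prime and $\rho(S)\geq m$, then
$$\varphi(m)\,(\dim_KT(S)+1)=22-\rho(S)+m-1\leq21.$$
So $\dim_KT(S)<r_m$ and Lemma \ref{lem:embed}, (i) applies. Conclude by Corollary \ref{cor:crit}.\qed
\smallskip

\noindent
{\it Proof of Theorem \ref{thm:aut}.}
Let $n\geq3$ be the order of the action of $g$ on $\sigma$. If $n$ is divisible by $3$ or $4$, apply Theorem \ref{thm:end}. Otherwise $n$ has a prime factor $m\geq5$, and $m\leq19$ because $\varphi(m)\leq21$. Replacing $g$ by a power, we can assume that its order is a power of $m$ and that it multiplies $\sigma$ by a primitive $m$-th root of unity.

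By Example \ref{ex:adm}, both $W(g)$ and $W_m$ are admissible and contain self-dual $\ko_K[1/m]$-lattices, and $\dim_KW(g)\leq r_m=\dim_KW_m$. Lemma \ref{lem:embed}, (i) or (iii) yields embeddings $T(S)\subset W(g)\hookrightarrow W_m$. Again, Corollary \ref{cor:crit} applies.\qed
\smallskip

\noindent
{\it Proof of Corollary \ref{cor:HC}.}
By the K\"unneth formula and the Lefschetz theorem on $(1,1)$-classes, the Hodge conjecture for $S\times S'$ amounts to the algebraicity of all morphisms of Hodge structures $f\colon T(S)\to T(S')$. If $f\ne0$, it is an isomorphism, so $S'$ satisfies the same hypothesis as $S$. Let $K=\QQ(\sqrt{-1})$ or $\QQ(\sqrt{-3})$ be the field in question and let $C_0$ be the corresponding elliptic curve. Theorem \ref{thm:end} provides curves $C_1,C_2$ and algebraic embeddings
$$\iota_1\colon T(S)\hookrightarrow H^1(C_1)\otimes H^1(C_0),\qquad\iota_2\colon T(S')\hookrightarrow H^1(C_2)\otimes H^1(C_0)$$
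with algebraic retractions $p_1,p_2$. Put $\tilde f=\iota_2\circ f\circ p_1$.

Extend coefficients to $K\subset\CC$ and write $H^1(C_0,K)=L\oplus\bar L$, with $L$ of type $(1,0)$. The projectors onto $L$ and $\bar L$ are $K$-linear combinations of algebraic correspondences. Observe also that a $K$-rational class of type $(r,r)$ is a $K$-linear combination of rational Hodge classes, because its complex conjugate is again of type $(r,r)$.

Decompose $\tilde f$ into four components according to $L\oplus\bar L$. The two diagonal components are tensor products of one of the projectors with a map $H^1(C_1,K)\to H^1(C_2,K)$ of type $(0,0)$. By the observation and the Lefschetz theorem on $C_1\times C_2$, they are $K$-linear combinations of algebraic correspondences. The component
$$H^1(C_1,K)\otimes L\to H^1(C_2,K)\otimes\bar L$$
maps a space of types $(2,0),(1,1)$ to a space of types $(1,1),(0,2)$. Its image is therefore spanned over $K$ by classes of type $(1,1)$. These are killed by $p_2$, as $T(S')$ contains no non-zero Hodge class. The same holds for the other off-diagonal component. Hence $f=p_2\circ\tilde f\circ\iota_1$ is a $K$-linear combination of algebraic classes. Being rational, it is algebraic.

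If $f$ is an isomorphism, lift $f$ and $f^{-1}$ to morphisms between $\tr(S)$ and $\tr(S')$. Both compositions are the identity on cohomology, and so are invertible by Kimura's nilpotence theorem.\qed

\begin{ex}\label{ex:sim}
Let $S$ be a very general fibre of $\ks\to U_4$. By Proposition \ref{prop:move}, (i), we have $T(S)=W_4$ and $\End(T(S))=\QQ(i)$, so $\rho(S)=2$. Multiplying the form on $T(S)$ by $3$ changes the Hermitian determinant by the norm $3^{10}$. The rescaled space thus embeds into $\Lambda_\QQ$, and the surjectivity of the period map realizes it as $T(S')$ for a projective K3 surface $S'$. As $3$ is not a norm from $\QQ(i)$, the surfaces $S$ and $S'$ are not isogenous. Nevertheless $\hh(S)\cong\hh(S')$ by Corollary \ref{cor:HC}.
\end{ex}

\subsection{} Finite-dimensionality has several known consequences, which now become unconditional for our surfaces.

\begin{cor}
Let $S$ be as in Theorem \ref{thm:aut} or Theorem \ref{thm:end}.

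{\rm (i)} A correspondence in $\CH^2(S\times S)$ that acts by zero on $H^{2,0}(S)$ acts nilpotently on $A_0(S)$.

{\rm (ii)} For every $n$, the subring of $\CH^\ast(S^n)$ generated by the pull-backs of divisors on $S$ and of the diagonal injects into cohomology, as conjectured by Voisin.

{\rm (iii)} Every smooth projective moduli space of Gieseker stable sheaves on $S$ has a Chow motive of abelian type.
\end{cor}

\begin{proof}
In (i), the induced endomorphism of $\tr(S)$ is homologically trivial, because $T(S)$ is irreducible. It is thus nilpotent, and $A_0(S)$ is the Chow group of $\tr(S)$ by \cite{KMP}. By Yin \cite{Yin}, assertion (ii) is equivalent to the finite-dimensionality of $\hh(S)$. By B\"ulles \cite{Buelles}, the motive of a moduli space as in (iii) is a summand of a sum of Tate twists of motives of powers of $S$.
\end{proof}

\begin{remark}
(i) Our results embed $T(S)$ algebraically into the cohomology of an abelian variety, namely a product of two Jacobians. We do not claim that the full Kuga--Satake correspondence is algebraic. This would require further Hodge classes on abelian varieties to be algebraic.

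(ii) The method says nothing about anti-symplectic involutions, for which there is no half twist. For primes $m\geq5$ it also leaves open the surfaces with $\dim_KT(S)=r_m$ whose Hermitian determinant differs from that of $W_m$.
\end{remark}

\end{document}
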